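\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[Th]{Definition}
\newtheorem{remark}[Th]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\sA}{\mathsf A}
\newcommand{\sM}{\mathsf M}
\newcommand{\LE}{\mathcal{LE}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\id}{\mathrm{id}}

\title{Integrated Local Energy Decay for Damped Magnetic Wave Equations with Chaotic Trapping}
\author{Claude}
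\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove local energy decay, with a loss of finitely many derivatives, for damped magnetic wave equations on stationary, asymptotically flat space-times in $1+3$ dimensions when geometric control fails on a hyperbolic set of topological dimension one. The damping may vanish identically, and nothing is assumed about the topological pressure or the Lyapunov exponents. We also prove a polynomial resolvent bound outside any finite union of strictly convex obstacles in $\R^3$ satisfying the no-eclipse condition. Both results follow from one theorem: a quantized symplectic map in two degrees of freedom has no quasimode of infinite order on a totally disconnected, locally maximal hyperbolic set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and Problem Set-Up}
Kofroth \cite{Kof23a,Kof23b} showed that a damping which meets every trapped ray restores local energy decay. Here we ask what remains true when a chaotic set of trapped rays avoids the damping. Such rays are unstable, so waves should still disperse. In two space dimensions, this is understood through the fractal uncertainty principle. In three dimensions, there are two expansion rates, their ratio is not controlled, and the known uncertainty principles do not apply. We treat the three-dimensional problem without restricting these rates.

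Let $g$ be a Lorentzian metric on $\R\times\R^3$ of signature $(-+++)$, and let
\[
P=(D_\alpha+A_\alpha)g^{\alpha\beta}(D_\beta+A_\beta)+iaD_t+V,\qquad D_\alpha=-i\partial_\alpha .
\]
We make the following standing assumptions.
\begin{itemize}
\item The coefficients are smooth, real, and independent of $t$, and $a\ge0$.
\item The field $\partial_t$ is uniformly time-like, and the slices $\{t=\mathrm{const}\}$ are uniformly space-like.
\item $P$ is \emph{asymptotically flat}. That is, with $m$ the Minkowski metric, for every $\alpha$,
\[
\sum_{j\ge0}\ \sup_{\ip x\approx2^j}\ip x^{|\alpha|}\Big(|\partial^\alpha(g-m)|+\ip x|\partial^\alpha(A,a)|+\ip x^2|\partial^\alpha V|\Big)<\infty .
\]
\end{itemize}
Up to scaling, the null bicharacteristics are the trajectories of the Hamiltonian
\[
p(x,\xi)=g^{jk}\xi_j\xi_k+2g^{0j}\xi_j+g^{00}
\]
on $p^{-1}(0)$. Let $K_0$ be the union of the bounded trajectories on which $a$ vanishes identically. The geometric control condition says that $K_0=\emptyset$.

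\begin{definition}\label{def:chaos}
The uncontrolled trapping is \emph{hyperbolic of dimension one} if $K_0$ is contained in a compact, locally maximal hyperbolic set of the flow on $p^{-1}(0)$ whose intersections with local transversals are totally disconnected.
\end{definition}

Suspensions of horseshoes are the basic examples. Their Hausdorff dimension is not restricted.

\subsection{Local Energy Spaces and Estimates}
We use the norms
\[
\norm u_{LE}=\sup_{j\ge0}\norm{\ip x^{-1/2}u}_{L^2(\R_+\times\{\ip x\approx2^j\})},\qquad
\norm f_{LE^*}=\sum_{j\ge0}\norm{\ip x^{1/2}f}_{L^2(\R_+\times\{\ip x\approx2^j\})},
\]
and $\norm u_{LE^1}=\norm{\partial u}_{LE}+\norm{\ip x^{-1}u}_{LE}$. Their fixed-time versions are $\LE$, $\LE^*$, and $\LE^1$. We also set
\[
\norm u_{\LE^1_\omega}=\norm u_{\LE^1}+|\omega|\norm u_{\LE},\qquad
\norm u_{\dot H^1_\omega}=\norm{\nabla u}_{L^2}+|\omega|\norm u_{L^2}.
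\]
We say that \emph{local energy decay holds with a loss of $N$ derivatives} if
\begin{equation}\label{LED}
\norm u_{LE^1}\lesssim\sum_{j\le N}\Big(\norm{\partial\partial_t^ju(0)}_{L^2}+\norm{\partial_t^jPu}_{LE^*}\Big).
\end{equation}
An undamped trapped ray forces $N>0$; see \cite{Ra69,Sb15}.

Replacing $D_t$ by $\omega$ gives an operator $P_\omega$, whose inverse for $\imag\omega<0$ is the resolvent $R_\omega$. The spectral obstructions are those of \cite{MST20,Kof23b}. A \emph{negative eigenfunction} is a non-zero $L^2$ solution of $P_\omega u=0$ with $\imag\omega<0$. A real $\omega\neq0$ is a \emph{resonance} if this equation has a non-zero outgoing solution in $\LE^1_\omega$. Zero is a resonance if it has a non-zero solution in the closure of $C_c^\infty$ in $\LE$.

\subsection{Past Results}
For non-trapping operators, Metcalfe, Sterbenz, and Tataru \cite{MST20} proved that local energy decay is equivalent to the absence of these obstructions. Under geometric control, local energy decay is due to Bouclet and Royer \cite{BR14} on product space-times and to Kofroth \cite{Kof23a,Kof23b} in the present setting. Time-dependent versions appear in \cite{KM25,AT26}. With no hypothesis on the trapping, one has only logarithmic decay \cite{Bu98,Mo16}, which corresponds to an exponential resolvent bound.

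For hyperbolic trapping, polynomial resolvent bounds and a resonance-free strip were obtained under a negative pressure condition by Ikawa \cite{Ik88} for obstacles and by Nonnenmacher and Zworski \cite{NZ09} for smooth operators. See \cite{PS10} for an improvement of the strip. Zworski \cite{Zw17} conjectured that the pressure condition is unnecessary.

The fractal uncertainty principle of Dyatlov and Zahl \cite{DZ16} and Bourgain and Dyatlov \cite{BD18} removes that condition for hyperbolic surfaces. Vacossin \cite{Va24} treated planar obstacles and totally disconnected trapping in two dimensions, and Tao \cite{Ta24} treated negatively curved surfaces. In higher dimensions, Cohen \cite{Co25} proved an uncertainty principle for sets which are porous on lines and applied it in constant curvature. Related work with unequal but constant expansion rates includes \cite{DJ24,Cu26}.

For a general horseshoe in two degrees of freedom, these methods meet two difficulties. First, the stable and unstable laminations are only H\"older continuous, with an exponent that may be very small. Second, porosity on lines fails, because a magnified non-conformal Cantor set can look like a comb of parallel segments \cite{BK13}. Two perpendicular combs obey no uncertainty principle.

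\subsection{Statement of Present Results}

\begin{Th}\label{thm:LED}
Let $P$ satisfy the standing assumptions and have no negative eigenfunctions or real resonances. Suppose that the uncontrolled trapping is hyperbolic of dimension one. Then there is an integer $N$ such that
\begin{equation}\label{res}
\norm{R_\omega}_{\LE^*\to\LE^1_\omega}\lesssim\ip\omega^N,\qquad\imag\omega<0,
\end{equation}
and local energy decay \eqref{LED} holds with a loss of $N$ derivatives.
\end{Th}

\begin{Th}\label{thm:obs}
Let $\mathcal O\subset\R^3$ be a finite union of disjoint, smooth, compact convex bodies with positive boundary curvature, none of which meets the convex hull of two others. Let $\Delta_D$ be the Dirichlet Laplacian on $\R^3\setminus\mathcal O$. For every $\chi\in C_c^\infty(\R^3)$ there is $N$ such that
\[
\norm{\chi(-\Delta_D-\omega^2\pm i0)^{-1}\chi}_{L^2\to L^2}\lesssim\omega^N,\qquad\omega\ge1 .
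\]
\end{Th}

To our knowledge, only exponential bounds were available in this generality. Both theorems follow from the next one. We use the semiclassical terminology of \cite{Zw12}.

\begin{Th}\label{thm:map}
Let $\kappa$ be a symplectomorphism between open subsets of $T^*\R^2$, and let $K$ be a compact, totally disconnected, locally maximal hyperbolic set for $\kappa$. Let $\mathcal M$ be a semiclassical Fourier integral operator of order zero associated with $\kappa$ and elliptic on $K$. Suppose that $u=u_h$ is polynomially bounded in $L^2(\R^2)$ and that
\[
\mathcal Mu=u+O(h^\infty),\qquad\Op(\chi)u=u+O(h^\infty)
\]
for every $\chi\in C_c^\infty$ equal to $1$ near $K$. Then $u=O(h^\infty)$.
\end{Th}

\begin{remark}
We do not obtain the resonance-free strip predicted in \cite{Zw17}, and the exponent $N$ is not explicit. The proof also uses in several places that the unstable manifolds are two-dimensional.
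\end{remark}

The argument is organized as follows.
\begin{enumerate}
\item Section \ref{sec:box}: On a large family of phase space boxes, the quasimode becomes a function whose support and Fourier support lie in magnified slices of $K$. No regularity of the laminations is needed.
\item Sections \ref{sec:hol} and \ref{sec:rule}: If such a box carries part of $u$, then the unstable slice is a comb of straight, parallel segments, with an error which is a power of $h$.
\item Section \ref{sec:end}: We deform the box, following these segments, until the stable and unstable combs cannot be perpendicular. This proves Theorem \ref{thm:map}.
\item Section \ref{sec:res}: We deduce Theorems \ref{thm:LED} and \ref{thm:obs}.
\end{enumerate}

\section{High Frequency Analysis}

Throughout this section, we suppose that Theorem \ref{thm:map} fails, so that $\norm u\ge h^N$ along a sequence $h\to0$. We pass to subsequences freely, and $N$ may change from line to line. \emph{Negligible} means $O(h^\infty)$. A uniformly negligible error stays negligible after $O(\log(1/h))$ steps, each of which multiplies it by a bounded factor.

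\subsection{Dynamical Framework}
We use the standard theory of hyperbolic sets \cite{KH95}. The local unstable and stable manifolds of $\rho\in K$ are transverse Lagrangians. Hence there are symplectic coordinates $(x,\xi)$ centered at $\rho$, with uniform $C^\infty$ bounds, in which they are $\{\xi=0\}$ and $\{x=0\}$. After replacing $\kappa$ and $\mathcal M$ by a power, we may assume the following: between any of these charts, $\kappa$ expands unstable vectors, and $\kappa^{-1}$ expands stable vectors, by factors in $[4,\Lambda/2]$. We fix
\[
\lambda=\frac{\log2}{\log\Lambda},\qquad\delta_0=\frac\lambda{20},\qquad\delta=\frac{\lambda\delta_0}4,\qquad0<\varepsilon\ll_\Lambda\delta,\qquad R=h^{-\varepsilon/10}.
\]

Let $u_\rho$ be the image of $u$ under a quantization of the chart at $\rho$. Suppose that $\rho'=\kappa(\rho)$, or that $\rho'$ is near $\rho$. For $w$ microlocalized near the origin,
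\begin{equation}\label{pair}
\ip{u_\rho,w}=\ip{u_{\rho'},\mathcal Tw}+O(h^\infty)\norm w .
\end{equation}
Here $\mathcal T$ is an elliptic Fourier integral operator, with uniform bounds, which quantizes $\kappa$ or the change of chart. We write $\mathcal X_\rho=\{x:(x,0)\in K\}$ and $\mathcal Y_\rho=\{\xi:(0,\xi)\in K\}$.

\begin{Lemma}\label{lem:conc}
Let $\nu<1/2$. Then $u$ is microlocally negligible outside the $h^\nu$-neighborhood of $K$. In particular, $\ip{u_\rho,w}$ is negligible if $w$ is polynomially bounded, is supported near $0$ at distance at least $h^\nu$ from $\mathcal X_\rho$, and has semiclassical frequency $|\xi|\le h^{1/2}$ up to a negligible error. The same holds with $x$ and $\xi$ exchanged and $\mathcal Y_\rho$ in place of $\mathcal X_\rho$.
\end{Lemma}

\begin{proof}
Let $r=h^{\nu'}$ with $\nu<\nu'<1/2$, and let $\chi_0$ be a fixed cutoff to a small neighborhood of $K$. Given $\chi_k$, let $\chi_{k+1}$ be $\chi_0$ times a cutoff, smooth on scale $r$, to the $r$-neighborhood of $\kappa(\supp\chi_k)$. Egorov's theorem in the class $S_{\nu'}$ and induction give $u=\Op(\chi_k)u+O(h^\infty)$ for $k\lesssim\log(1/h)$. The same holds for $\kappa^{-1}$.

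Thus $u$ is concentrated on the midpoints of $O(r)$-pseudo-orbits of length $C\log(1/h)$ near $K$. For large $C$, shadowing and local maximality place these points within $O(r)$ of $K$. Finally, the local product structure gives $\dist(x,\mathcal X_\rho)\lesssim|\xi|$ and $\dist(\xi,\mathcal Y_\rho)\lesssim|x|$ for $(x,\xi)\in K$.
\end{proof}

\subsection{Reduction to the Fourier Transform}\label{sec:box}
A \emph{box} is an orbit $\rho_n=\kappa^n(\rho_0)$ in $K$ together with invertible $2\times2$ matrices satisfying $\sA_{n+1}=d\kappa(\rho_n)|_{\xi=0}\,\sA_n$. All of these may depend on $h$. The box represents the phase space cell $x=\sA_nz$, $\xi=h\sA_n^{-T}\zeta$, with $|z|,|\zeta|\lesssim1$. The singular values $L_n\ge s_n$ of $\sA_n$ both grow geometrically in $n$.

\begin{definition}
The \emph{core} of a box is the interval $[n_-,n_+]$ of times at which $L_n\ge h^{1/2+\varepsilon}$ and $s_n\le h^{1/2-\varepsilon}$. The box is \emph{admissible} if $L_n/s_n\le h^{\delta-1/2}$ throughout its core.
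\end{definition}

Note that $L_{n_-}\approx h^{1/2+\varepsilon}$ and $s_{n_+}\approx h^{1/2-\varepsilon}$. We parametrize the unstable and stable manifolds by
\[
F^n(z)=\kappa^{n-n_-}(\sA_{n_-}z,0)\quad(n\ge n_-),\qquad
G^n(\zeta)=\kappa^{n-n_+}(0,h\sA_{n_+}^{-T}\zeta)\quad(n\le n_+).
\]
Let $X$ and $Y$ be the sets of points in the closed disc of radius $3R$ which are mapped into $K$ by $F^{n_-}$ and $G^{n_+}$, respectively.

We call two polynomially bounded functions of $z$ \emph{equivalent} if one can be turned into the other by $O(\log(1/h))$ operators $b(z/R,D_z/R)$ and a scalar factor between $h^N$ and $h^{-N}$. Each step is required to hold microlocally on $\{|z|,|\zeta|\le3R\}$, and the symbols $b$ must be uniformly elliptic there and bounded in $C^\infty$. Up to a negligible error, one such operator enlarges supports and Fourier supports by at most $R^{-3/4}$.

\begin{prop}\label{prop:flat}
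An admissible box has the following properties.
\begin{enumerate}
\item For core times $n$ and $|z|\le3R$, we have $\norm{dF^n(z)-\sA_n}\le R^{-40}L_n$ and $|\det dF^n(z)|\approx L_ns_n$. Moreover, $s_n(dF^n)^{-1}$ is bounded in $C^\infty$ as a function of $z/R$.
\item The functions $u_{\rho_n}\circ F^n$, for core times with $s_n\ge h^{1/2}$, are all equivalent. Let $v$ be any one of them, cut off microlocally to $|z|,|\zeta|\le R$. Then $v$ and $\hat v$ are negligible outside the $R^{-1/2}$-neighborhoods of $X$ and $Y$, respectively.
\item Suppose that $L_n/s_n\ge h^{-1/3}$ at some core time. Then there is a unit vector $e_*$, the \emph{axis} of the box, such that $|\sA_ne|=L_n(|\ip{e,e_*}|+o(1))$ for all core times and all unit vectors $e$. Moreover, $G^{n_-}=\chi^*\circ\iota$, where $\iota=\id+O(R^{-40})$ in $C^1$ and $|\partial_{e_*}\chi^*|\lesssim h^{1/2-\varepsilon}$.
\end{enumerate}
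\end{prop}

\begin{proof}
We construct equivalent functions $v_n$, one for each core time. We also construct maps $\chi_n$ and $\chi_n^*$ such that
\begin{equation}\label{nearid}
\chi_n^{-1}F^n\ \text{ and }\ (\chi_n^*)^{-1}G^n\ \text{ equal }\ \id+O(R^{-90})\ \text{ in }C^\infty,
\end{equation}
in the variables $z/R$ and $\zeta/R$.

\smallskip\noindent\textbf{Case I: $L_n/s_n\le R^{100}$ at some core time.}
Then the core has length $O(\log R)$, and $R^{-C}h^{1/2}\le s_n\le L_n\le R^Ch^{1/2}$ throughout it. On the relevant region, the generating function of $\kappa$ differs from its quadratic part by $O(R^Ch^{3/2})$, in $C^\infty$ as a function of $(z,\zeta)/R$. This difference can be absorbed into the amplitude. We may therefore take $v_n=u_{\rho_n}\circ\sA_n$, $\chi_n=\sA_n$, and $\chi_n^*=h\sA_n^{-T}$.

\smallskip\noindent\textbf{Case II: $L_n/s_n>R^{100}$ throughout the core.}
After orthogonal changes of coordinates, we may write
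\[
\sA_n=\begin{pmatrix}\ell_n&\ell_nd_n\\0&\sigma_n\end{pmatrix},\qquad\vartheta_n=\frac{\sigma_n}{\ell_n},
\]
with $\ell_{n_-}=L_{n_-}$ and $d_{n_-}=0$. The derivative of $\kappa$ on $\{\xi=0\}$ is then
\[
\operatorname{diag}\Big(\frac{\ell_{n+1}}{\ell_n},\frac{\sigma_{n+1}}{\sigma_n}\Big)\,\mathsf N,\qquad\mathsf N=\begin{pmatrix}1&\varkappa\\0&1\end{pmatrix},\quad\varkappa=O(1),
\]
and $d_{n+1}=d_n+\varkappa\vartheta_n$. By induction, $|d_n|\le R^{-99}$, $\ell_n\sim L_n$, and $\sigma_n\sim s_n$ on the core.

Rescale by $x=R\ell_ny$ and $\xi=Rh\sigma_n^{-1}\eta$. The semiclassical parameter becomes $\hbar_n=\vartheta_nR^{-2}$. We absorb the diagonal factor above into the coordinates at the next time. Since $\kappa$ preserves both coordinate planes, one step then has generating function
\begin{equation}\label{gen}
\ip{\mathsf N^{-1}y,\eta}+S_1+S_2+S_3 .
\end{equation}
Here $S_1=O(R\ell_n)$ is linear in $\eta$, $S_2=O(Rh/\sigma_n)$ is linear in $y$, and $S_3=O(R^2h\ell_n/\sigma_n)$ vanishes to second order on both planes. These bounds, and the ones below, hold in $C^\infty$ on bounded sets.

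We next follow two curves. Let $y_2=\phi_n(y_1)$ be the forward images in $\{\eta=0\}$ of the line $\phi_{n_-}=0$. Let $\eta_1=\psi_n(\eta_2)$ be the backward images in $\{y=0\}$ of the line $\psi_{n_+}=0$. On $\{\eta=0\}$, one step is $y\mapsto\mathsf Ny+O(R\ell_n)$. In each $C^k$ norm, therefore,
\[
\frac{\norm{\phi_{n+1}}}{\vartheta_{n+1}}\le\big(1+C\norm{\phi_n}+CR\ell_n\big)\frac{\norm{\phi_n}}{\vartheta_n}+C\frac{R\ell_n}{\vartheta_n}.
\]
We sum this using $\vartheta_n^{-1}\lesssim h^{\delta-1/2}$ and the geometric growth of $\ell_n$, and we argue in the same way for $\psi_n$. This gives
\begin{equation}\label{ab}
\norm{\phi_n}+R\ell_n\lesssim\alpha_n:=R\sigma_nh^{\delta-1/2},\qquad
\norm{\psi_n}+\frac{Rh}{\sigma_n}\lesssim\beta_n:=\frac{Rh}{\ell_n}h^{\delta-1/2}.
\end{equation}
On the core,
\begin{equation}\label{key}
\alpha_n,\ \beta_n\le R^{-100},\qquad\alpha_n\beta_n=R^4h^{2\delta}\hbar_n\le\hbar_n .
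\end{equation}
The last inequality is the reason for the definition of admissibility. Define
\[
\chi_n(z)=\big(\ell_nz_1,\ \sigma_nz_2+R\ell_n\phi_n(z_1/R)\big),\qquad
\chi_n^*(\zeta)=h\Big(\frac{\zeta_1}{\ell_n}+\frac R{\sigma_n}\psi_n(\zeta_2/R),\ \frac{\zeta_2}{\sigma_n}\Big).
\]
In the variables $z/R$ and $\zeta/R$, each step on the unstable or stable manifold is $\id+O(\alpha_n+\beta_n+\vartheta_n)$. Summing over the core gives \eqref{nearid}.

Now take the Fourier transform in the second variable, so that functions depend on $w=(y_1,\eta_2)=(z_1,\zeta_2)/R$. Put
\[
\Phi_n(w)=-\phi_n(w_1)w_2+w_1\psi_n(w_2).
\]
We define $v_n$ by multiplying $u_{\rho_n}(\ell_nz_1,\sigma_nz_2)$ by $e^{-i\Phi_n/\hbar_n}$ in this representation. The step \eqref{gen} maps the graph of $d\Phi_n$ to the graph of $d\Phi'$ for some $\Phi'$. We claim that, up to a constant,
\begin{equation}\label{phase}
\Phi'/\hbar_n=\Phi_{n+1}/\hbar_{n+1}+O(1).
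\end{equation}

To see this, multiply $(\phi_n,S_1)$ by $s/\alpha_n$ and $(\psi_n,S_2)$ by $t/\beta_n$, and drop $S_3$. The resulting function $\Phi'_{s,t}(w)$ is a non-degenerate critical value. It is smooth in $(s,t,w)$ with uniform bounds, and $\Phi'_{0,0}=0$. Since $S_3=O(\alpha_n\beta_n)$, we get
\[
\Phi'=\Phi'_{\alpha_n,0}+\Phi'_{0,\beta_n}+O(\alpha_n\beta_n).
\]
At $(s,t)=(\alpha_n,0)$, the step is the cotangent lift of the map on $\{\eta=0\}$, and the Lagrangian is the conormal bundle of the graph of $\phi_n$. Its image is the conormal bundle of the image curve. Thus $\Phi'_{\alpha_n,0}/\hbar_n=-\phi_{n+1}(w_1)w_2/\hbar_{n+1}$. In the same way, $\Phi'_{0,\beta_n}/\hbar_n=w_1\psi_{n+1}(w_2)/\hbar_{n+1}$. Now \eqref{phase} follows from \eqref{key}.

Let $\varpi$ be the variable dual to $w$. The operator $e^{-i\Phi'/\hbar_n}\mathcal Te^{i\Phi_n/\hbar_n}$ is an elliptic $\hbar_n$-Fourier integral operator which preserves the zero section. Its generating function has the form
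\[
\ip{w+r(w),\varpi}+\ip{Q(w,\varpi)\varpi,\varpi},\qquad r=O(\alpha_n+\beta_n),\quad Q=O(1).
\]
On $\{|z|,|\zeta|\lesssim R\}$, we have $\varpi=\vartheta_n\theta$ with $\theta$ bounded. The phase divided by $\hbar_n$ is therefore
\[
R^2\ip{w,\theta}+O\big(R^2(\alpha_n+\beta_n+\vartheta_n)\big).
\]
So the operator is pseudodifferential there, with parameter $R^{-2}$ and a bounded elliptic symbol. By \eqref{pair} and \eqref{phase}, all the $v_n$ are equivalent.

\smallskip\noindent\textbf{Conclusion.}
Parts (1) and (3) follow from \eqref{nearid} and the formulas for $\chi_n$ and $\chi^*_n$. The hypothesis of (3) excludes Case I, and $e_*=(1,0)$.

If $s_n\ge h^{1/2}$, then \eqref{ab} gives $\psi_n/\hbar_n=O(R^3h^\delta)$. Hence $v_n$ is equivalent to $u_{\rho_n}\circ\chi_n$, and by \eqref{nearid} to $u_{\rho_n}\circ F^n$.

Take a test function of frequency $O(R)$ supported at distance $R^{-3/4}$ from $X$. Its image under $\chi_{n_+}$ is supported at distance $\gtrsim R^{-3/4}h^{1/2-\varepsilon}$ from $\mathcal X_{\rho_{n_+}}$. Each derivative of this image costs $O(Rh^{\varepsilon-1/2})$. By Lemma \ref{lem:conc}, the test function pairs negligibly with $v_{n_+}$.

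Since $\phi_{n_-}=0$, the function $\hat v_{n_-}$ is a multiple of the semiclassical Fourier transform of $u_{\rho_{n_-}}$, composed with $\chi^*_{n_-}$. The same argument confines it to the $R^{-3/4}$-neighborhood of $Y$. Equivalence enlarges these neighborhoods by $O(R^{-3/4}\log(1/h))$, which proves (2).
\end{proof}

For an invertible matrix $\sM$, let
\[
\Gamma_{\sM,z,\zeta}(y)=|\det\sM|^{-1/2}e^{-|\sM^{-1}(y-z)|^2/2+i\zeta\cdot y},\qquad
\mathcal V(\sM,z,\zeta)=|\ip{v,\Gamma_{\sM,z,\zeta}}| .
\]

\begin{definition}
An admissible box \emph{carries} $u$ if $\mathcal V(I,z,\zeta)\ge h^N$ for some $N$ and some $|z|+|\zeta|\le h^{-o(1)}$.
\end{definition}

This does not depend on the choice of $v$, because the operators $b(z/R,D_z/R)$ are almost diagonal on Gaussians.

\begin{Lemma}\label{lem:refine}
Let a box carry $u$. Let $\norm\sM\le1$ and $\norm{\sM^{-1}}\le h^{-\varepsilon_0}$, with $\varepsilon_0\ll\varepsilon$. There is $z_*\in X$ with $|z_*|\le h^{-o(1)}$ such that the box with orbit $F^n(z_*)$ and matrices $dF^n(z_*)\sM$ carries $u$, provided that it is admissible. Its unstable maps are $F^n(z_*+\sM\iota(z))$, with $\iota=\id+O(R^{-20})$ in $C^1$ for $|z|\le R$.
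\end{Lemma}

\begin{proof}
The Gaussian $\Gamma_{I,z,\zeta}$ is a Gaussian average of translates of $\Gamma_{\sM,z,\zeta}$. Hence $\mathcal V(\sM,z',\zeta)\ge h^N$ for some $|z'|\le h^{-o(1)}$. By Proposition \ref{prop:flat}, some $z_*\in X$ satisfies $|\sM^{-1}(z'-z_*)|\le\log(1/h)$. It remains to compare the coordinates of the two boxes.

The two cores begin within $C\varepsilon_0\log(1/h)$ steps of each other. During these steps, the relevant sets have diameter at most $h^{1/2}$, and the singular values are at least $h^{1-\delta+2\varepsilon}$. So the nonlinear terms contribute $O(h^{\delta-3\varepsilon})$ to $\iota$, with all derivatives.

Now choose a time $n$ with $s_n\approx h^{1/2-\varepsilon/2}$. It lies in both cores. The change of chart at this time preserves $\{\xi=0\}$, so its generating function is linear in $\xi$ up to $O(|\xi|^2)$. On the frequencies in question, $|\xi|^2/h\le h^{\varepsilon/2}$. Taylor expansion shows that $\mathcal T$ is the change of the variable $x$ composed with an asymptotic series in $h\partial_x$ and $h\partial_x^2$. By Proposition \ref{prop:flat}(1), applied to the new box, this series is an equivalence in its coordinates.
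\end{proof}

\subsection{Holomorphic Models for the Expansion}\label{sec:hol}
Fix an admissible box, with time shifted so that $n_-=0$, and a point $q\in X$ with $|q|\le R$. We use the coordinate $x-\sA_0q$ at time $0$ and the chart at $F^n(q)$ at time $n\ge1$. Let $\iota_n$ be the map $\kappa^{-1}$ on the unstable manifold, from time $n+1$ to time $n$. Let $\pi_n$ be its Taylor polynomial of a large fixed degree $D_0$. On a small fixed ball $\D\subset\C^2$ about the origin,
\begin{equation}\label{bilip}
\Lambda^{-1}|w-w'|\le|\pi_n(w)-\pi_n(w')|\le\tfrac12|w-w'| .
\end{equation}
Set
\[
\Psi_n=q+\sA_0^{-1}\pi_0\circ\dots\circ\pi_{n-1},\qquad\tilde F^n=\Psi_n^{-1}\ \text{ on }\Psi_n(\D).
\]
By bounded distortion, $|\det d\tilde F^n|$ is everywhere comparable to its value $J_n$ at $q$. The numbers $J_n$ increase with $n$.

Below, $B(r)$ is the complex ball of radius $r$ about $0$, and $\Omega$ is a complex ellipsoid centered at $q$ with semi-axes between $h$ and $R$. The \emph{exit time} $\ex(\Omega)$ is the largest $n$ with $\Omega\subset\Psi_n(\D/10)$. It decreases as $\Omega$ grows, it is comparable to $\log(1/h)$, and $\sup_\Omega|\tilde F^{\ex(\Omega)}|\approx1$.

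Part (1) of the next lemma is the elementary half of non-stationary normal form theory \cite{GK98}. Part (2) is in the spirit of Yomdin \cite{Yo87}.

\begin{Lemma}\label{lem:hol}
\leavevmode
\begin{enumerate}
\item At real points of $\Psi_n(\D/10)$, we have $\tilde F^n=H_n\circ F^n$, where $H_n(0)=0$ and $\norm{dH_n-I}\le1/10$.
\item For each $\epsilon>0$ there is $D$ with the following property. If $n\le\ex(\Omega)-\epsilon\log(1/h)$, then $\tilde F^n$ agrees on $\Omega$ with a polynomial of degree $D$, up to $O(h^{10})$.
\item For each $\epsilon>0$ there is $\epsilon'>0$ such that dilating $\Omega$ by $h^{-\epsilon'}$ lowers its exit time by at most $\epsilon\log(1/h)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) On the real points of $\D/2$, consider $(\pi_k\cdots\pi_{n-1})^{-1}\iota_k\cdots\iota_{n-1}$. Lowering $k$ by one inserts a map $\pi^{-1}\iota=\id+O(|y|^{D_0+1})$ at a point with $|y|\le2^{k-n}|x|$. The first two derivatives of $(\pi_k\cdots\pi_{n-1})^{-1}$ are $O(\Lambda^{3(n-k)})$. So the change is $O\big(|x|^{D_0}(2^{-D_0}\Lambda^3)^{n-k}\big)$ in $C^1$. For $D_0$ large and $\D$ small, these changes have a small sum. The map with $k=0$ is $H_n$.

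(2) All iterates of $\Omega$ up to time $n$ have size $O(h^{\epsilon\log2})$. Split $[0,n]$ into $O_\epsilon(1)$ blocks, each so short that its map is holomorphic and bounded on a ball of radius $h^{(\epsilon\log2)/2}$. Replace each block by a Taylor polynomial of high degree. The errors are an arbitrarily high power of $h$, and they are amplified by at most $\Lambda^n\le h^{-C}$.

(3) Apply (2), with a small $\epsilon''$, to the dilated ellipsoid at the latest permitted time. On that ellipsoid, the supremum of $|\tilde F^n|$ is at least $h^{C\epsilon''}$. By Bernstein's growth inequality for polynomials, its supremum on $\Omega$ is $\gtrsim h^{C\epsilon''+D\epsilon'}$. So $\Omega$ exits within $C(\epsilon''+D\epsilon')\log(1/h)$ further steps. Choose $\epsilon''$ and then $\epsilon'$.
\end{proof}

By (1), any Hausdorff limit of the sets $\tilde F^n(X\cap\Omega)$, with $n\le\ex(\Omega)$, is a bi-Lipschitz image of a subset of $K$. It is therefore \emph{totally disconnected}. Reversing time gives the same statements for the stable maps, with base point $0\in Y$.

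\subsection{An Uncertainty Principle}\label{sec:rule}
We begin with a qualitative statement. Its first half is a variant of the watermelon theorem of Kashiwara and H\"ormander, and we follow Sj\"ostrand's proof \cite{Sj82}.

\begin{Lemma}\label{lem:melon}
Let $f\in\mathcal S'(\R^2)$ and $r_j\to\infty$. Let $Y_\infty$ be a closed set containing every limit point of the sets $r_j^{-1}\supp\hat f$ in the disc of radius $2$. Suppose that the set $\mathcal E$ of unit vectors $e$ with $[-e,e]\subset Y_\infty$ is finite. Then arbitrarily near each boundary point of $\supp f$, there is a non-trivial segment in $\supp f$ perpendicular to an element of $\mathcal E$.
\end{Lemma}

\begin{proof}
Let $Z=\supp f$ and $W_j(z)=\big(f,e^{-r_j(z-\cdot)^2/2}\big)$ for $z\in\C^2$. Let $U$ be the upper semicontinuous regularization of $\limsup r_j^{-1}\log|W_j|$. It is plurisubharmonic or identically $-\infty$, and
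\[
U(x+iy)\le\tfrac12\big(|y|^2-\dist(x,Z)^2\big).
\]
Writing $W_j$ in terms of $\hat f$ also shows that $U(x+iy)<|y|^2/2$ when $|y|<2$ and $-y\notin Y_\infty$.

Suppose that an open disc in the complement of $Z$ touches $Z$ at a point. We take this point to be $0$ and the center to be $\varrho e$, with $|e|=1$. We claim that $e\in\mathcal E$. The function
\[
\mathcal U(s+i\sigma)=U\big((s+i\sigma)e\big)+\tfrac12(s^2-\sigma^2)
\]
is subharmonic. It is at most $0$ for $0\le s\le\varrho$ and at most $s^2/2$ for $s\le0$. If $e\notin\mathcal E$, then $\mathcal U$ is negative near some point of the imaginary axis. By the maximum principle and Hopf's lemma, $\mathcal U\le-cs$ near the origin for $s\geq0$. Averaging over a small circle gives $\mathcal U(0)<0$. By Hartogs' lemma, $W_j$ tends to zero exponentially near $0$. Since $r_jW_j\to2\pi f$, this contradicts $0\in Z$.

Such touching points are dense in the boundary of $Z$. For $y$ near $\varrho e/2$, every nearest point of $Z$ is close to $0$. The direction from that point to $y$ lies in the finite set $\mathcal E$, so it equals $e$. Hence $\dist(y,Z)$ has constant gradient $e$, and the nearest points $y-\dist(y,Z)e$ fill a segment perpendicular to $e$.
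\end{proof}

The next proposition turns these segments into a statement with a power of $h$.

\begin{prop}\label{prop:rule}
There is $\varepsilon_1\in(0,\varepsilon)$ such that the following holds for all sufficiently small $\varepsilon_0>0$ and every admissible box which carries $u$.
\begin{enumerate}
\item There are a unit vector $e$, called a \emph{ruling} of the box, and a time $n$ such that $F^n$ maps the disc $\{|z|\le h^{-3\varepsilon_0}\}$ into a local unstable manifold, and on this disc
\begin{equation}\label{rule}
\norm{dF^n}\lesssim1,\qquad|dF^ne|\le h^{\varepsilon_1},\qquad\sup_{B'}\norm{dF^n}\ge h^{\lambda\varepsilon_1/4}
\end{equation}
for every sub-disc $B'$ of radius $h^{3\varepsilon_0}$.
\item If some core time $\tau$ has $L_\tau/s_\tau\ge h^{-1/3}$ and $s_\tau\le h^{1-3\delta_0}$, then the ruling and the axis satisfy $\ip{e,e_*}\to0$.
\end{enumerate}
\end{prop}

\begin{proof}
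Let $t=\varepsilon/40$. We will choose exponents $t',t_1,\dots,t_4$ and a degree $D$ which depend only on $t$ and the dynamics. They determine $\varepsilon_1$ and the permitted range of $\varepsilon_0$. After these and $\varepsilon_0$ are fixed, we take $\gamma$ and $\eta$ small, then $m$ large, and then $T$ large. All of these are independent of $h$. Let $k_*=\lfloor t\log(1/h)/\log T\rfloor$.

\smallskip\noindent\textbf{Step 1: A chain of wave packets.}
Let $\sM_0=I$, and let $(z'_{-1},\zeta_{-1})$ be the point at which the box carries $u$. For $0\le k\le k_*$, let $(z_k,\zeta_k)$ maximize $\mathcal V(\sM_k,z,\zeta)/\Delta(z,\zeta)^m$, where
\[
\Delta(z,\zeta)=1+|\sM_k^{-1}(z-z'_{k-1})|+T^{-1}|\sM_k^{T}(\zeta-\zeta_{k-1})| .
\]
Write $\mathcal V_k$ and $\Delta_k$ for the values at the maximizer. Then
\begin{equation}\label{temp}
\mathcal V(\sM_k,z,\zeta)\le\mathcal V_k\big(1+|\sM_k^{-1}(z-z_k)|+|\sM_k^{T}(\zeta-\zeta_k)|\big)^m .
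\end{equation}
Write $\Gamma_{\sM_k,z_k,\zeta_k}$ as an average of narrower Gaussians, and use \eqref{temp} for the tails. This produces a point $z_k'$ with
\begin{equation}\label{fine}
|\sM_k^{-1}(z_k'-z_k)|\le T^{\gamma/2},\qquad\mathcal V(\sM_k/T,z_k',\zeta_k)\ge T^{-2}\mathcal V_k .
\end{equation}

Define the \emph{lifetime} of a segment to be the largest $n$ for which $F^n$ maps it into the local unstable manifold of a point of $F^n(X)$. In the coordinates $\sM_k^{-1}z$, consider the unit segments centered within $T^{\gamma-1}$ of $z_k'$. Choose one of maximal lifetime, and let $e_k$ be its direction. Put $\sM_{k+1}=\sM_k\mathsf D_k$, where $\mathsf D_k$ multiplies $e_k$ by $T^{-\gamma}$ and $e_k^\perp$ by $T^{-1}$.

Expanding the Gaussian in \eqref{fine} in the family $\Gamma_{\sM_{k+1},z,\zeta}$ gives $\mathcal V_{k+1}\ge T^{-5}\Delta_{k+1}^m\mathcal V_k$. Since $v$ is polynomially bounded,
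\begin{equation}\label{budget}
\mathcal V_k\ge h^{N},\qquad\sum_k\log\Delta_k\le\frac Nm\log(1/h),
\end{equation}
with $N$ independent of $m$ and $T$. Note that $\norm{\sM_k^{-1}}\le R^{1/4}$. By Proposition \ref{prop:flat}, there is $q\in X$ with $|\sM_{k_*}^{-1}(q-z_{k_*})|\le\log(1/h)$. For large $m$, we have $|q|\le h^{-\varepsilon_0}$.

We use the holomorphic model at $q$. Put
\[
\Omega_k=q+\sM_kB(T^{1/2}),\qquad n_k=\ex(\Omega_k),
\]
and let $n_k^*$ be the stable exit time of $\sM_k^{-T}B(1)$. Both sequences are monotone, with total variation $O(\log(1/h))$. Call $k$ \emph{regular} if $\eta k_*\le k\le(1-\eta)k_*$ and, for all $j$,
\begin{equation}\label{reg}
\Delta_j\le T^{\gamma(|j-k|+1)/2},\qquad|n_j-n_k|+|n_j^*-n_k^*|\le C_1|j-k| .
\end{equation}
If $m$ and $C_1=C_1(t,\eta,T)$ are large, then \eqref{budget} and the Hardy--Littlewood maximal inequality show that at most $3\eta k_*$ indices are irregular. For regular $k$, summing geometric series gives
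\begin{equation}\label{close}
|\sM_k^{-1}(q-z_k)|+|\sM_{k+1}^{-1}(q-z_k')|\lesssim T^\gamma,\qquad|\sM_k^T\zeta_k|\lesssim T^2 .
\end{equation}

\smallskip\noindent\textbf{Step 2: Limits at regular indices.}
Let $k=k(h)$ be any sequence of regular indices. Our conclusions hold along a subsequence of every such sequence. The inequalities derived from them in Steps 3 and 5 therefore hold for all regular $k$ once $h$ is small.

By \eqref{temp} and \eqref{close}, normalized multiples of $v(q+\sM_k\cdot)$ converge to a non-zero tempered distribution $f$. Its support lies in the limit of $\sM_k^{-1}(X-q)$, and its Fourier support lies in the limit of $\sM_k^TY$.

For each $j\ge0$, the maps $\tilde F^{n_{k-j}}(q+\sM_k\cdot)$ converge on $B(T^{1/2+\gamma j})$ to a holomorphic map $\mathcal F_j$. By \eqref{reg} and \eqref{bilip}, the restriction of $\mathcal F_j$ to $B(T^{1/2})$ is $\mathcal F_0$ followed by an injective map. Since $\Omega_{k+1}$ exits at most $C_1$ steps after $\Omega_k$, the map $\mathcal F_0$ is not constant. It sends $\supp f\cap B(T^{1/2})$ into a totally disconnected set. Hence this part of $\supp f$ has empty interior, and $\mathcal F_0$ is constant on every segment contained in it.

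On the stable side, \eqref{reg} shows that the exit time of $\sM_k^{-T}B(r)$ is at least $n_k^*-C(1+\log r)$ for fixed $r\ge1$. So there are radii $r_j\to\infty$ for which the exit times at $r_j$ and $4r_j$ differ by a bounded amount. Let $h\to0$ and then $j\to\infty$ in the corresponding rescaled stable models. We obtain a non-constant holomorphic map $\mathcal G$ on $B(4)$ with $\mathcal G(0)=0$. It sends the limit points of $r_j^{-1}\supp\hat f$ into a totally disconnected set. Thus $\mathcal G$ vanishes on every segment $[-e,e]$ of such limit points, and this can happen for only finitely many $e$. Lemma \ref{lem:melon} applies.

By analytic continuation and a limiting argument, through every point of $\supp f\cap B(T^{1/2})$ there passes a line on which $\mathcal F_0$ is constant. By \eqref{temp} and \eqref{fine}, the rescaled limit of $z_k'$ lies within $T^{\gamma-1}/2$ of $\supp f$. So one of the segments competing in Step 1 has lifetime exceeding $n_k$ by an amount tending to infinity. The same is then true of the chosen segment. We conclude that
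\begin{equation}\label{line}
\mathcal F_0\text{ is constant on a line of direction }\lim e_k\text{ passing within }CT^{\gamma-1}\text{ of }0 .
\end{equation}

\smallskip\noindent\textbf{Step 3: The Jacobian at the exit time is small.}
Let $\mathfrak a_k=|\det\sM_k|J_{n_k}$. Since $\tilde F^{n_k}$ maps $\Omega_k$ injectively into $\D$, we have $\mathfrak a_k\lesssim1$. For every $k$, we have $\mathfrak a_{k+1}\ge T^{-2}\mathfrak a_k$.

Let $k$ be regular. In the rescaled coordinates, the double of $\Omega_{k+1}$ lies within $CT^{-1/2}$ of the complexification of the line \eqref{line}. There, $\norm{d\mathcal F_0}\lesssim T^{-1/2}$. So the radii of $\Omega_{k+1}$ have images of length $O(1/T)$ at time $n_k$. At time $n_{k+1}$, one of them has length $\gtrsim1$.

At some point, therefore, the derivative of the map between these two times has norm $\gtrsim T$. This forces $\Lambda^{n_{k+1}-n_k}\gtrsim T$, so its other singular value is at least $2^{n_{k+1}-n_k}\gtrsim T^\lambda$. By bounded distortion, $J_{n_{k+1}}\gtrsim T^{1+\lambda}J_{n_k}$, with a constant independent of $T$. Hence $\mathfrak a_{k+1}\ge T^{\lambda/2}\mathfrak a_k$. Multiplying over $k$ gives
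\begin{equation}\label{area}
J_{n_0}\lesssim h^{t'},\qquad t'=\lambda t/4 .
\end{equation}

\smallskip\noindent\textbf{Step 4: Curves with small image.}
By Lemma \ref{lem:hol}(3), we can choose $t_1<t'/10$ such that
\[
\Lambda^{\ex(q+B(h^{t_1}))-n_\circ}\le h^{-t'/10},\qquad\text{where }\Omega_\circ=q+B(h^{-t_1}),\quad n_\circ=\ex(\Omega_\circ).
\]
By \eqref{area}, the set $\tilde F^{n_\circ}(\Omega_\circ)\subset\C^2$ has volume $O(h^{2t'-4t_1})$. It therefore contains no ball of radius $h^{t'/3}$. So for each $z\in\Omega_\circ$, there is a unit vector $\theta\in\C^2$ such that the curve
\[
\mathsf c_z(s)=\Psi_{n_\circ}\big(\tilde F^{n_\circ}(z)+s\theta\big),\qquad s\in\C,
\]
leaves $\Omega_\circ$ at some $|s|\le h^{t'/3}$. We restrict $\mathsf c_z$ to the largest disc about $0$ on which it stays in $\Omega_\circ$. These curves have two properties.
\begin{enumerate}
\item[(a)] Up to $O(h^{10})$, the curve $\mathsf c_z$ is a polynomial of degree $D=D(t')$. Indeed, it extends holomorphically to a fixed disc, where it is $O(h^{-1})$.
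\item[(b)] For $n\le\ex(q+B(h^{t_1}))$, the map $\tilde F^n$ varies by at most $h^{t'/5}$ along $\mathsf c_z$, wherever it is defined. This follows from \eqref{bilip}.
\end{enumerate}
The error in (a) is smaller than every quantity below, so we identify $\mathsf c_z$ with its Taylor polynomial.

\smallskip\noindent\textbf{Step 5: The curve through $q$ is straight.}
Let $k_1=\lfloor t_1\log(1/h)/\log T\rfloor$, and take a sequence of regular indices $k<k_1$. After rescaling and reparametrization, the curves $\mathsf c_z$ converge to non-constant polynomial curves in $\C^2$. By (b), each $\mathcal F_j$ is constant along them.

Take a limit curve through a point where $\mathcal F_0$ differs from its value on the line \eqref{line}. This curve never meets the complexified line. The defining function of the line restricts to a polynomial without zeros, so it is constant. Thus the curve is a parallel line. It follows that $\mathcal F_0$ is constant in the direction $\lim e_k$ on an open set, and hence everywhere. In particular, the limit of $\mathsf c_q$ also has this direction.

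Let $\varrho_k$ be the radius of the largest disc on which $\mathsf c_q$ stays in $\Omega_k$, and put
\[
\mathfrak b_k=|\det\sM_k|^{-1}\sup_{|s|,|s'|\le\varrho_k}\big|\det\big(\mathsf c_q(s)-q,\ \mathsf c_q(s')-q\big)\big|\le T .
\]
Bernstein's inequality gives $\mathfrak b_{k+1}\ge T(\varrho_{k+1}/\varrho_k)^{2D}\mathfrak b_k$. By Schwarz's lemma, $\varrho_{k+1}\ge\varrho_k/T$ for every $k$.

For regular $k<k_1$, the $e_k^\perp$ component of the rescaled curve is $o(1)$, so $\varrho_{k+1}\ge T^{-\gamma}\varrho_k/2$. If $\gamma\ll1/D$, then $\mathfrak b_{k+1}\ge T^{1/2}\mathfrak b_k$ at these indices. Taking $\eta\ll t_1/(tD)$ and multiplying gives $\mathfrak b_0\lesssim h^{t_2}$, where $t_2=t_1/4$. So, for $|s|\le\varrho_0$, the curve $\mathsf c_q$ lies within $O(h^{t_2})$ of a complex line.

\smallskip\noindent\textbf{Step 6: All the curves are parallel.}
We now make the first part of Step 5 quantitative. This rigidity is related to Furter's description of limits of polynomial coordinates \cite{Fu02}. Choose unitary coordinates with $q=0$ in which the line just found is $\{z_2=0\}$.

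We use two facts about a polynomial $Q$ of degree $D$ on $\{|s|\le\varrho\}$, both obtained by factoring. If $Q$ has no zero there, then $|Q(s)-Q(0)|\le C_D|Q(0)||s|/\varrho$. Consequently, any $Q$ takes every value within $c_D\sup|Q-Q(0)|$ of $Q(0)$.

Let $S=h^{-t_3}$, with $t_3$ so small that
\[
S^D\le h^{-t_2/3},\qquad\Lambda^{\ex(B(1))-\ex(B(2S))}\le h^{-t_2/4}.
\]
Write $F=\tilde F^{\ex(B(10))}$ and $F'=\tilde F^{\ex(B(2S))}$. On $|s|\le CS\varrho_0$, the first component of $\mathsf c_q$ takes all values $|z_1|\le S$, while the second is $O(S^Dh^{t_2})$. By (b) and Cauchy's estimate,
\[
|F'(z_1,0)|\lesssim h^{t_2/2},\qquad|z_1|\le S .
\]

Let $z\in B(1)$ satisfy $|F(z)|\ge h^{t_2/5}$. Then $|F'(z)|\ge h^{9t_2/20}$. By (b), the curve $\mathsf c_z$ avoids $\{z_2=0\}$ until it leaves $B(S)$, at some radius $\varrho$. Its second component is therefore $z_2+O(|s|/\varrho)$, and its first component has supremum at least $S/2$. On the smaller disc $|s|\le CS^{-1/D}\varrho$, the first component still takes all values of modulus at most $2$. Using (b) again, we see that $F$ varies by $O(S^{-1/D})$ on the horizontal slice of $B(1)$ through $z$.

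The same bound is trivial on a slice containing no such point $z$. Hence $|\partial_{z_1}F|\le h^{t_4}$ on $B(1/2)$, where $t_4=t_3/(2D)$. In the original coordinates, $F$ commutes with complex conjugation. So $|\partial_eF|\lesssim h^{t_4}$ on $q+B(1/2)$ for some real unit vector $e$.

Finally, let $\varepsilon_1=t_4/2$ and $\epsilon\ll\varepsilon_1$, and put
\[
n=\ex\big(q+B(h^{-4\varepsilon_0})\big)-\lceil\epsilon\log(1/h)\rceil .
\]
By Lemma \ref{lem:hol}(2), on this ball $\tilde F^n$ is a polynomial of degree $D'=D'(\epsilon)$ up to $O(h^{10})$. It vanishes at $q$, and its supremum is at least $h^{C\epsilon}$. Take $\varepsilon_0\ll\epsilon/D'$. Comparing norms of polynomials on different real and complex balls gives \eqref{rule} for $\tilde F^n$. By Lemma \ref{lem:hol}(1), it holds for $F^n$ as well. This proves (1).

\smallskip\noindent\textbf{Step 7: Proof of (2).}
Repeat Steps 1 and 2 with $t=\varepsilon_0$ and $\mathsf D_k=T^{-1}I$, omitting the choice of segments and \eqref{line}.

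The lower bound in \eqref{rule} gives $2^{n_k-n}\lesssim h^{-\lambda\varepsilon_1/4-\varepsilon_0}$. Hence $\Lambda^{n_k-n}h^{\varepsilon_1}\to0$, and $\mathcal F_0$ is constant in the direction $\lim e$.

On the stable side, $\norm{dG^{n_-}(0)}=h/s_{n_-}\ge h^{3\delta_0}$. So the unit ball exits at most $j$ steps before time $n_-$, where $2^j\approx h^{-3\delta_0}$. Since $\Lambda^j\approx h^{-3/20}$, Proposition \ref{prop:flat}(3) gives
\[
|\partial_{e_*}G^{n'}|\lesssim R^{-40}\norm{dG^{n'}}+h^{1/4}
\]
at all the stable exit times $n'$ used in Step 2. Therefore $\mathcal G$ is constant in the direction $\lim e_*$, and it vanishes on no other line through $0$.

By Lemma \ref{lem:melon}, $\mathcal F_0$ is constant on a segment perpendicular to $\lim e_*$. As $\mathcal F_0$ is not constant, this segment must have direction $\lim e$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:map}}\label{sec:end}
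Fix $\varepsilon_0\ll\varepsilon_1$, and let $\mu=h^{\varepsilon_0}$. Given a box which carries $u$ and has ruling $e$, we apply Lemma \ref{lem:refine} in one of two ways.
\begin{itemize}
\item A \emph{squeeze} uses $\sM e=e$ and $\sM e^\perp=\mu e^\perp$.
\item A \emph{shrink} uses $\sM=\mu I$.
\end{itemize}
We make only $O(1/\varepsilon_0)$ moves, so bounded factors may be ignored.

If the new box is admissible, then its ruling $e'$ satisfies
\begin{equation}\label{persist}
e'=\pm e+O(h^{\varepsilon_1/2}).
\end{equation}
To see this, use the earlier of the two times given by \eqref{rule}. Since the dynamics expands, both $e$ and $\sM e'$ have images of size $O(h^{\varepsilon_1})$ at that time, throughout the new unit disc. At some point of this disc, the derivative has norm $\gtrsim h^{\varepsilon_1/4}$. So the two directions agree up to $O(h^{3\varepsilon_1/4}/\mu)$. Applying $\sM^{-1}$ gives \eqref{persist}.

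\smallskip\noindent\textbf{The first box.}
Expand $u$ in coherent states. One coefficient is at least $h^N$. By Lemma \ref{lem:conc}, the center of that state lies within $h^{1/2-o(1)}$ of a point $\rho_0\in K$. The box with $\sA_0=h^{1/2}I$ is admissible and falls under Case I of Proposition \ref{prop:flat}. It therefore carries $u$.

\smallskip\noindent\textbf{Squeezing.}
We squeeze until some core time $\tau$ has $L_\tau/s_\tau\ge h^{2\delta_0-1/2}$. A move extends the core by $O(\varepsilon_0\log(1/h))$ steps. By Proposition \ref{prop:flat}(1), it multiplies the largest ratio $L_n/s_n$ on the core by at most $h^{-C\varepsilon_0}$. So all these boxes are admissible.

By Proposition \ref{prop:flat}(1) and \eqref{persist}, after $k$ moves we have
\[
L_0\approx|\sA_0e|\approx h^{1/2},\qquad s_0\approx\mu^kh^{1/2}.
\]
Thus time $0$ stays in the core, and the process stops. For the last box, Proposition \ref{prop:flat}(3) at time $0$ gives $|\ip{e,e_*}|\gtrsim1$. Hence
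\begin{equation}\label{near}
|\sA_\tau e|\approx L_\tau .
\end{equation}

\smallskip\noindent\textbf{Shrinking.}
We now shrink until the larger singular value at time $\tau$ is at most $h^{1/2}$. We must check that the boxes remain admissible. In this paragraph and the next three, all notation refers to the last squeezed box, and $n_*$ is its time in \eqref{rule}. By Proposition \ref{prop:flat}(1), $n_*>n_+$. After $j$ shrinks, the singular values at time $n$ are comparable to those of $\mu^jdF^n(z)$, for some $|z|\le h^{-o(1)}$. Also, $\mu^j\gtrsim\mu h^{1/2}/L_\tau$.

We first consider $n\le n_*$. Choose $i$ with $\Lambda^i\approx h^{-\delta_0/2}$. For $n_-\le n\le n_++i$, the ratio of the singular values is at most $h^{\delta_0-1/2}$. For $n_++i\le n\le n_*$, the singular values of $dF^n(z)$ lie between $c\,2^ih^{1/2}$ and $C$. Their ratio is therefore $O(h^{\lambda\delta_0/2-1/2})$. Both bounds are smaller than $h^{\delta-1/2}$.

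It remains to show that the new core ends before $n_*$. Choose $z_0$ in the unit disc with $\norm{dF^{n_*}(z_0)}\ge h^{\varepsilon_1/4}$. By \eqref{rule}, the least expanded direction $e'$ of this matrix is $\pm e+o(1)$. By \eqref{near}, $|dF^\tau(z_0)e'|\approx L_\tau$. Hence
\[
|\det dF^{n_*}(z_0)|\gtrsim h^{\varepsilon_1/4}\,2^{n_*-\tau}L_\tau .
\]
The least expanded direction of $dF^\tau(z_0)$ makes an angle $\gtrsim1$ with $e'$. Its image has length $\approx s_\tau$ at time $\tau$, and length $\gtrsim\norm{dF^{n_*}(z_0)}\gtrsim L_\tau$ at time $n_*$. So $\Lambda^{n_*-\tau}\gtrsim h^{-1/3}$, and therefore $2^{n_*-\tau}\gtrsim h^{-\lambda/3}$.

By bounded distortion, the determinant has the same lower bound at $z$, where $\norm{dF^{n_*}}\lesssim1$. The smaller singular value of $\mu^jdF^{n_*}(z)$ is thus
\[
\gtrsim h^{1/2+\varepsilon_0+\varepsilon_1/4-\lambda/3}\gg h^{1/2-\varepsilon}.
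\]
This proves admissibility.

\smallskip\noindent\textbf{The contradiction.}
The time $\tau$ stays in the core while we shrink. The ratio $L_\tau/s_\tau$ is preserved, and so is \eqref{near}, by \eqref{persist}. Hence the final box has $|\ip{e,e_*}|\gtrsim1$. It also has $s_\tau\lesssim h^{1-2\delta_0}$, so Proposition \ref{prop:rule}(2) gives $\ip{e,e_*}\to0$. This contradiction proves Theorem \ref{thm:map}.\qed

\section{Resolvent Theory and Local Energy Decay}\label{sec:res}

We pass from maps to flows by the Poincar\'e section reduction of Nonnenmacher, Sj\"ostrand, and Zworski \cite{NSZ11}. Only its microlocal part is needed.

\begin{prop}\label{prop:flow}
Let $P_h$ be a semiclassical differential operator on $\R^3$ with real principal symbol $p$. Let $K\subset p^{-1}(0)$ be a hyperbolic set as in Definition \ref{def:chaos}. Suppose that $u$ is locally polynomially bounded, that $P_hu$ is locally negligible, and that $\operatorname{WF}_h(u)\subset K$. Then $\operatorname{WF}_h(u)=\emptyset$.
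\end{prop}

\begin{proof}
Since $K$ is transversally totally disconnected, there are finitely many small disjoint sections $\Sigma_j\subset p^{-1}(0)$ whose boundaries avoid $K$ and whose union meets every orbit in $K$. Near $\Sigma_j$, an elliptic Fourier integral operator conjugates $P_h$ microlocally to $hD_{y_1}$ \cite[Chapter 12]{Zw12}. There, $u$ becomes a function $u_j$ of the two transverse variables, with wave front set in $K\cap\Sigma_j$.

Propagation from one section to the next is an elliptic Fourier integral operator quantizing the return map \cite{NSZ11}. Place the sections disjointly in $T^*\R^2$. Then $\sum u_j$ satisfies the hypotheses of Theorem \ref{thm:map}, so it is negligible. Propagation of singularities finishes the proof.
\end{proof}

We use three known facts about asymptotically flat operators. None of them involves trapping.
\begin{enumerate}
\item[(R1)] If $P$ is stationary and has no negative eigenfunctions or real resonances, then $R_\omega$ is holomorphic for $\imag\omega<0$. It is bounded from $\LE^*$ to $\LE^1_\omega$, uniformly on bounded subsets of this half-plane \cite[Propositions 2.1, 2.5, and 2.10]{MST20}.
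\item[(R2)] For each large $r$, the exterior estimate
\[
\norm u_{LE^1([0,T]\times\{|x|>2r\})}\lesssim_r\norm{\partial u(0)}_{L^2}+\norm{\partial u(T)}_{L^2}+\norm u_{L^2([0,T]\times\{|x|\approx r\})}+\norm{Pu}_{LE^*[0,T]}
\]
holds uniformly in $T$ \cite[Section 3]{MST20}.
\item[(R3)] Small asymptotically flat perturbations of the flat wave operator satisfy \eqref{LED} with $N=0$ \cite{MT12}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:LED}]
Suppose that \eqref{res} fails for every $N$. By (R1), there are a sequence $|\omega|\to\infty$ with $\imag\omega<0$ and functions $u=R_\omega f$ such that
\[
\norm u_{\LE^1_\omega}=1,\qquad\norm f_{\LE^*}=O(|\omega|^{-\infty}).
\]
Since the coefficients are real,
\[
\imag\big(\bar\omega\ip{P_\omega u,u}\big)=|\imag\omega|\big(\ip{P_0u,u}-|\omega|^2\ip{g^{00}u,u}\big)+|\omega|^2\ip{au,u}.
\]
For large $|\omega|$, the expression in parentheses on the right is comparable to $\norm u_{\dot H^1_\omega}^2$. Therefore
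\begin{equation}\label{flux}
|\imag\omega|\,\norm u_{\dot H^1_\omega}^2+\norm{a^{1/2}u}_{L^2}^2=O(|\omega|^{-\infty}).
\end{equation}
Hardy's inequality gives $\norm u_{\dot H^1_\omega}\gtrsim1$, so $\imag\omega=O(|\omega|^{-\infty})$. Complex conjugation replaces $(\omega,A)$ by $(-\bar\omega,-A)$. We may thus assume that $\operatorname{Re}\omega=1/h>0$. Then $h^2P_\omega$ has real principal symbol $p$.

Apply (R2) to $e^{i\omega t}u$ on $[-T,0]$, let $T\to\infty$, and use \eqref{flux}. This gives
\[
\norm u_{\LE^1_\omega(|x|>2r)}\lesssim_r h\,\norm u_{\LE^1_\omega(|x|\approx r)}+O(h^\infty).
\]
By iteration, for each $k$ there is a ball outside of which $u=O(h^k)$ in $\LE^1_\omega$. By \eqref{flux}, $u$ is locally negligible on $\{a>0\}$.

Every trajectory outside $K_0$ is unbounded or meets $\{a>0\}$. Ellipticity and propagation of singularities therefore give $\operatorname{WF}_h(u)\subset K_0$. By Proposition \ref{prop:flow} and elliptic regularity, $u$ is negligible in $H^1_{loc}$. Since $u=O(h)$ outside a ball, this contradicts the normalization. So \eqref{res} holds.

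By Plancherel's theorem, applied to each pair of dyadic annuli, \eqref{res} implies \eqref{LED} for functions vanishing near $t=0$. For general data, let $\tilde P$ be a stationary operator as in (R3) which equals $P$ outside a ball. Let $\chi(x)$ and $\chi_1(x)$ vanish on that ball and equal $1$ near infinity, with $\chi_1\chi=\chi$. Let $\beta(t)$ equal $1$ near $0$ and vanish for $t\ge1$. Solve
\[
\tilde Pw=\chi Pu+\beta[P,\chi]u
\]
with the same Cauchy data as $\chi u$. Then $w=\chi u$ near $t=0$. By (R3) and the energy estimate on $[0,1]$, the right side of \eqref{LED} controls $\norm{\partial_t^jw}_{LE^1}$ for $j\le N$.

The function $u-\chi_1w-\beta(1-\chi)u$ vanishes near $t=0$. Its image under $P$ consists of cutoffs of $Pu$, compactly supported first-order terms in $w$, and such terms in $u$ for $t\le1$. All of these are controlled in $LE^*$, together with $N$ time derivatives. This proves \eqref{LED}.
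\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obs}]
The two signs are related by conjugation. If the bound fails, there are outgoing Dirichlet solutions of $(-h^2\Delta-1)u=f$, along a sequence $h\to0$, with $f$ negligible and supported in a fixed ball, and with $u$ of unit $L^2$ norm on a larger ball.

Near infinity, $u$ is the free outgoing resolvent applied to a compactly supported, polynomially bounded source. By Green's formula, its far field is negligible. By Stone's formula, $u$ therefore agrees, up to a locally negligible error, with the free incoming resolvent applied to the same source. Far from the obstacle, its wave front set is thus both outgoing and incoming, and so it is empty. By the propagation theorem of Melrose and Sj\"ostrand \cite{MS78}, the wave front set of $u$, up to the boundary, lies in the trapped set.

Under the no-eclipse condition, all trapped rays meet the boundary transversally. They form a locally maximal hyperbolic set on which the billiard map is conjugate to a subshift of finite type \cite{Ik88}. At a transversal reflection, the Dirichlet condition relates the incoming and outgoing parts of $u$ by an elliptic Fourier integral operator. So the proof of Proposition \ref{prop:flow} applies, with sections placed between consecutive reflections. It shows that $u$ is locally negligible, which is a contradiction.
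\end{proof}

\end{document}
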